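\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cH{\mathcal H}
\def\cP{\mathcal P}
\def\eps{\varepsilon}
\def\one{{\bf 1}}
\def\jj{\langle j\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title[Periodically driven crystals]{Dispersion and effective mass theorems in periodically driven crystals}
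\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Schr\"odinger equation on $\R^d$ with a smooth potential that is periodic in space and in time. The dimension and the size of the potential are arbitrary. For every driving frequency, we prove that almost every Bloch fibre has pure point quasi-energy spectrum, and that the Sobolev norms of solutions with Schwartz data stay bounded for all times. For almost every frequency, and for all frequencies if $d=1$, we prove that the monodromy operator has purely absolutely continuous spectrum and that every state spreads ballistically. This extends the theorem of Thomas to driven crystals. We also derive effective mass equations for the resulting bands. The main tool is a continuation of the bands to complex frequencies.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

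\subsection{Description of the problem}
An electron in a crystal submitted to a periodic forcing of frequency $\omega>0$ is described by the equation
\begin{equation}\label{eq:schro}
i\partial_t\psi(t,x)+\frac12\Delta_x\psi(t,x)-V(\omega t,x)\psi(t,x)=0,\qquad \psi|_{t=0}=\psi_0\in L^2(\R^d).
\end{equation}
Let $\Gamma$ be a lattice of $\R^d$, $d\geq1$, and set $\T=\R/2\pi\Z$ and $Y=\R^d/\Gamma$. Both tori carry their normalized measure. Our only assumption on the potential is the following.
\begin{itemize}
\item[\textbf{H0}] The function $V$ is real-valued and belongs to $\cC^\infty(\T\times Y)$.
\end{itemize}
Such equations model irradiated crystals and shaken optical lattices, see~\cite{RL20}.

When $V$ does not depend on time, the dynamics is understood through three facts. There is a complete family of Bloch bands. No band is flat, so that the spectrum is absolutely continuous (Thomas~\cite{Th73}) and the motion is ballistic (Asch and Knauf~\cite{AK98}). Finally, what does not disperse on the macroscopic scale is governed by effective mass equations~\cite{AP05}. Chabu, Fermanian Kammerer and Maci\`a~\cite{CFM20,CFM22} have carried this last description to degenerate critical points and to band crossings. Their work starts from the Bloch decomposition, as does the recent proof of the generic non-degeneracy of band edges~\cite{TY26}. The aim of this article is to establish the three facts for the driven equation~\eqref{eq:schro}, where the existence of bands is already a problem.

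\subsubsection{Floquet-Bloch theory}
Let $\Gamma^*=\{n\in\R^d:\ n\cdot\Gamma\subset2\pi\Z\}$ and let $\cB$ be a unit cell of~$\Gamma^*$. We write $\psi(x)=\int_\cB{\rm e}^{ik\cdot x}\psi_k(x)\,dk$ with $\psi_k\in L^2(Y)$. The propagator $U_\omega(t)$ of~\eqref{eq:schro} is then the direct integral of the propagators $U_{\omega,k}(t)$ generated on $L^2(Y)$ by $\frac12|D_y+k|^2+V(\omega t,y)$. We call $U_\omega(2\pi/\omega)$ the \emph{monodromy operator}. Following Howland and Yajima~\cite{Ho74,Ya77}, one introduces the self-adjoint \emph{quasi-energy operator}
\[
K(\omega,k)=\omega D_s+\frac12|D_y+k|^2+V(s,y)\qquad\text{on } L^2(\T_s\times Y_y).
\]
If $K(\omega,k)\varphi=\lambda\varphi$, then
\begin{equation}\label{eq:floquet}
U_{\omega,k}(t)\varphi(0,\cdot)={\rm e}^{-i\lambda t}\varphi(\omega t,\cdot),
\end{equation}
and ${\rm e}^{is}\varphi$ is an eigenfunction for $\lambda+\omega$. When $K(\omega,k)$ has an orthonormal basis of eigenfunctions, those whose eigenvalue lies in $[0,\omega)$ give, for each fixed $s$, an orthonormal basis of $L^2(Y)$.

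The operator $K(\omega,k)$ is not elliptic. For $V=0$ its eigenvalues $\omega m+\frac12|n+k|^2$, with $m\in\Z$ and $n\in\Gamma^*$, are typically dense in $\R$. Each mode is therefore nearly resonant with modes of arbitrarily high energy, and no analytic band can be expected~\cite{HKK97}. The argument of Thomas, which continues a band to complex~$k$, has no starting point.

\subsubsection{Earlier results}
On a single fibre, Howland~\cite{Ho89} excluded absolutely continuous spectrum under a condition of growing gaps, which fails on tori of dimension $d\geq2$. Pure point spectrum has been obtained by KAM methods for small potentials and most frequencies, see Duclos and \v{S}\v{t}ov\'{\i}\v{c}ek~\cite{DS96} and, on the torus of any dimension, Eliasson and Kuksin~\cite{EK09}. For large potentials, Bourgain~\cite{Bo99} proved that Sobolev norms grow more slowly than any power of $t$, and this holds on all flat tori~\cite{BM19}.

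On the whole space, Krichever~\cite{Kr89} constructed formal Bloch solutions and finite-gap potentials for $d=1$. Effective equations have been derived for weak forcing by Allaire and Vanninathan~\cite{AV06} and by Sagiv and Weinstein~\cite{SW22}. We know of no earlier result giving the spectral type of the monodromy operator for a general $V$. The question is not a formal one, since in tight-binding models a periodic field can flatten a band exactly. This is the dynamic localization of Dunlap and Kenkre~\cite{DK86}.

\subsection{Existence of the bands and absence of heating}

\begin{definition}
The pair $(\omega,k)$ is \emph{regular} if $K=K(\omega,k)$ has an orthonormal basis of eigenfunctions, if each eigenspace $E=\ker(K-\lambda)$ is a finite dimensional subspace of $\cC^\infty(\T\times Y)$, and if $K-\lambda$ maps $\cC^\infty(\T\times Y)$ onto $\cC^\infty(\T\times Y)\cap E^\perp$.
\end{definition}

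\begin{theorem}\label{theo:bands}
Assume {\bf H0}.
\begin{enumerate}
\item For every $\omega>0$, the pair $(\omega,k)$ is regular for almost every $k$. Moreover,
\[
\sup_{t\in\R}\|U_\omega(t)\psi_0\|_{H^r(\R^d)}<\infty\qquad\text{for all } r\geq0 \text{ and }\psi_0\in\mathcal S(\R^d).
\]
\item Let $k\in\R^d$ be fixed or, more generally, be a Lipschitz function of $\omega$. For almost every $\omega>0$, the pair $(\omega,k)$ is regular and
\[
\sup_{t\in\R}\|U_{\omega,k}(t)\psi_0\|_{H^r(Y)}<\infty\qquad\text{for all } r\geq0 \text{ and }\psi_0\in\cC^\infty(Y).
\]
\end{enumerate}
\end{theorem}

Thus a strong or resonant forcing never heats the electron indefinitely. For $k=0$, Part~(2) is a stability theorem on flat tori that requires no smallness of the potential. We show in Section~\ref{sec:bands} that the eigenvalues form countably many Lipschitz bands, defined on compact sets of parameters.

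\subsection{Dispersion}
The next statement is our main result.

\begin{theorem}\label{theo:thomas}
Assume {\bf H0}. There is a set $\mathcal N\subset(0,\infty)$ of Lebesgue measure zero, which is empty if $d=1$, such that the following holds for $\omega\notin\mathcal N$.
\begin{enumerate}
\item The spectrum of the monodromy operator is purely absolutely continuous.
\item For every solution of~\eqref{eq:schro}, the measures $t^d|\psi(t,tv)|^2dv$ converge narrowly, as $t\to+\infty$, to a measure $\varsigma$ such that
\[
\varsigma(\{v\in\R^d:\ v\cdot e=c\})=0\qquad\text{for all } e\in\Gamma\setminus\{0\}\text{ and } c\in\R.
\]
\end{enumerate}
\end{theorem}

In particular $\varsigma$ has no atom. This excludes bound states, and also wave packets that travel without spreading.

\begin{corollary}\label{cor:decay}
Let $\omega\notin\mathcal N$ and $\rho(t)=o(t)$. Every solution of~\eqref{eq:schro} satisfies
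\[
\lim_{t\to+\infty}\ \sup_{x_0\in\R^d}\int_{|x-x_0|\leq\rho(t)}|\psi(t,x)|^2dx=0.
\]
If $\psi_0\in\mathcal S(\R^d)$, then $\|\psi(t)\|_{L^\infty}\to0$ as $t\to+\infty$.
\end{corollary}

We do not know whether $\mathcal N$ can be non-empty when $d\geq2$, and the proof gives no rate of decay.

\begin{remark}
A crystal in a uniform oscillating field has the Hamiltonian $\frac12|D_x+\omega a'(\omega t)|^2+V_{\rm per}(x)$, with $a\in\cC^\infty(\T,\R^d)$. A translation by $a(\omega t)$ and a change of phase reduce it to~\eqref{eq:schro} with $V(s,x)=V_{\rm per}(x+a(s))$. Our results therefore cover fields of any amplitude.
\end{remark}

\subsection{Effective mass equations}
We now add impurities, in the scaling of~\cite{AP05,CFM22}:
\begin{equation}\label{eq:eps}
\left\{\begin{array}{l}
i\partial_t\psi^\eps+\dfrac12\Delta_x\psi^\eps-\dfrac1{\eps^2}V\Big(\dfrac{\omega t}{\eps^2},\dfrac x\eps\Big)\psi^\eps-V_{\rm ext}(t,x)\psi^\eps=0,\\[3mm]
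\psi^\eps(0,x)={\rm e}^{ik\cdot x/\eps}\,W_0(x,x/\eps),\qquad W_0\in\mathcal S(\R^d,\cC^\infty(Y)).
\end{array}\right.
\end{equation}
Here $V_{\rm ext}$ is real-valued, continuous and bounded, together with all its $x$-derivatives.

Assume that $(\omega,k)$ is regular, and let $(\lambda_l)_{l\geq1}$ be the distinct eigenvalues of $K(\omega,k)$ in $[0,\omega)$. Let $E_l$ be the eigenspaces and $\Pi_l$ the orthogonal projectors on them. For smooth $f$, let $R_lf$ be the smooth solution of $(K(\omega,k)-\lambda_l)u=(1-\Pi_l)f$ that is orthogonal to $E_l$. With
\[
X(\xi)=\xi\cdot(D_y+k),\qquad\xi\in\R^d,
\]
we define two Hermitian operators on $E_l$,
\[
A_l(\xi)=\Pi_lX(\xi)\Pi_l,\qquad B_l(\xi)=\frac12|\xi|^2\Pi_l-\Pi_lX(\xi)R_lX(\xi)\Pi_l .
\]
We expand $W_0(x,y)=\sum_la_{l,0}(x;0,y)$ with $a_{l,0}\in\mathcal S(\R^d,E_l)$, and we let $a_l^\eps(t,x;\cdot,\cdot)\in E_l$ solve
\begin{equation}\label{eq:env}
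i\partial_ta^\eps_l=\frac1\eps A_l(D_x)a^\eps_l+B_l(D_x)a^\eps_l+V_{\rm ext}(t,x)a^\eps_l,\qquad a_l^\eps|_{t=0}=a_{l,0}.
\end{equation}

\begin{theorem}\label{theo:mass}
Assume {\bf H0} and let $(\omega,k)$ be regular. For every $T>0$,
\[
\lim_{L\to\infty}\limsup_{\eps\to0}\sup_{|t|\leq T}\Big\|\psi^\eps(t,x)-\sum_{l\leq L}{\rm e}^{i(k\cdot x/\eps-\lambda_lt/\eps^2)}a_l^\eps\Big(t,x;\frac{\omega t}{\eps^2},\frac x\eps\Big)\Big\|_{L^2(\R^d_x)}=0.
\]
Suppose in addition that $\lambda_l$ is simple whenever $a_{l,0}\neq0$. Then, for all $t\neq0$ and all continuous compactly supported $\phi$,
\[
\lim_{\eps\to0}\int_{\R^d}\phi(x)|\psi^\eps(t,x)|^2dx=\sum_{l\,:\,A_l=0}\ \int_{\R^d}\phi(x)\|a_l(t,x)\|_{E_l}^2dx,
\]
where $a_l$ solves the effective mass equation $i\partial_ta_l=B_l(D_x)a_l+V_{\rm ext}a_l$ with datum $a_{l,0}$.
\end{theorem}

The first assertion allows crossings of any kind. Unlike those of~\cite{CFM22}, our data concentrate at one quasi-momentum. By Theorem~\ref{theo:bands}~(2), this quasi-momentum can be prescribed in advance. For instance, if $V$ is even in $y$ and $k=0$, then $A_l=0$ for every simple eigenvalue.

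\subsection{Ideas of the proofs and organisation of the paper}
The resonant modes $(m,n)$ of high energy satisfy $\omega m\approx-|n|^2/2$. Hence $m$ is large and always has the same sign. We use this fact twice.

First, the quasi-energies of these modes vary with the parameters much faster than those of the low modes, so that resonances are rare. Section~\ref{sec:high} turns non-resonance into regularity, and Section~\ref{sec:res} eliminates the resonances and proves Theorem~\ref{theo:bands}. This part follows the multiscale method of Bourgain~\cite{Bo98,Bo99}, and relies on his separation lemma for lattice points (Appendix~\ref{app:chains}).

Second, when $\omega$ becomes complex, all these quasi-energies leave the real axis on the same side. In Section~\ref{sec:bands} we deduce that each band extends holomorphically to a sawtooth domain of frequencies. By the uniqueness theorem of Riesz and Privalov, a failure of dispersion for a set of real frequencies of positive measure persists for complex ones. This use of boundary uniqueness in a small divisor problem is inspired by Marmi and Sauzin~\cite{MS11}.

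For complex $\omega$ the spectrum is discrete, but an estimate in the style of Thomas is only available when $\Im\omega$ is large. A subharmonicity argument bridges the gap in Section~\ref{sec:complex}. (A parameter is also sent to infinity in~\cite{FH26}, to exclude flat bands of static operators.) Theorems~\ref{theo:thomas} and~\ref{theo:mass} are proved in Section~\ref{sec:proofs}.

\section{Control of the high frequencies}\label{sec:high}

\subsection{Notation}
We fix $0<\omega_-<\omega_+$ and $k_+>0$, and we set
\[
\cP=[\omega_-,\omega_+]\times\{|k|\leq k_+\},\qquad J=[0,\omega_+].
\]
It suffices to work in one such set at a time, with $k_+$ so large that the ball contains $\cB$. A complex triple $(\omega,k,\lambda)$ is \emph{admissible} if it lies within distance $\min(1,\omega_-/2)$ of $\cP\times J$. The constants are uniform over admissible triples.

Fourier series identify $L^2(\T\times Y)$ with $\ell^2(\Z\times\Gamma^*)$, whose norm is written $\|\cdot\|$. For a site $j=(m,n)$ we put $|j|=|m|+|n|$ and $\jj=1+|m|+|n|^2$. Distances between sites refer to $|\cdot|$. For $r\in\R$, $\cH^r$ is the space with norm $\|u\|_r=\|\jj^ru\|$, so that $\bigcap_r\cH^r=\cC^\infty(\T\times Y)$. We denote by $\Psi^{-\infty}$ the space of operators that are bounded from $\cH^{-r}$ to $\cH^r$ for all $r$, equipped with these norms.

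The operator $K=K(\omega,k)$ is the sum of the convolution by $\widehat V$ and of the multiplication by
\[
d_j=\omega m+\frac12(n+k)\cdot(n+k).
\]
For a finite set of sites $\Lambda$, $K_\Lambda$ is the matrix $\one_\Lambda K\one_\Lambda$.

A \emph{scale} $M$ is a power of $2$. We set
\[
\mathcal A_M=\{M\leq\jj<2M\},\qquad\mathcal A_M^*=\{M/2\leq\jj\leq4M\}.
\]
If $j\in\mathcal A_M^*$ and $|d_j-\lambda|\leq\sqrt M$, then $\big|m\Re\omega+\frac12|n|^2\big|\leq C\sqrt M$. Hence there is $c_0\in(0,1)$ such that, for large $M$, these sites satisfy
\begin{equation}\label{eq:where}
-m\geq2c_0M\quad\text{and}\quad n\cdot\alpha\geq2\sqrt{c_0M}
\end{equation}
for some $\alpha$ among the $2d$ vectors $\pm e_1,\dots,\pm e_d$ of the canonical basis. We define the boxes
\[
\Lambda_{M,\alpha}=\{j\in\mathcal A_M^*:\ -m\geq c_0M,\ n\cdot\alpha\geq\sqrt{c_0M}\},\qquad\Lambda_M^0=\{\jj\leq c_0M/16\}.
\]
Each of them has $O(M^{1+d/2})$ elements.

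\begin{definition}
Let $b\geq0$. An admissible triple is \emph{$b$-good at scale $M$} if $\|(K_{\Lambda_{M,\alpha}}-\lambda)^{-1}\|\leq M^b$ for all $\alpha$.
\end{definition}

This is a closed condition on the triple.

\subsection{The estimate at one scale}

\begin{proposition}\label{prop:scale}
Let $b,p\geq0$. There is $C>0$ such that, if $(\omega,k,\lambda)$ is $b$-good at scale $M$, then for $u\in\ell^2$ and $f=(K-\lambda)u$,
\[
\|\one_{\mathcal A_M}u\|\leq CM^b\|\one_{\mathcal A_M^*}f\|+CM^{-p}\|u\|_{-p}.
\]
\end{proposition}

\begin{proof}
We may assume that $M$ is large. Let $C_0\geq1$ be the constant of Lemma~\ref{lem:chain}. Put $\ell=M^\theta$ with $\theta=1/(9C_0+9)$, and fix an integer $q\geq1$ with $\theta q\geq2p+b$.

Write $V=V'+V''$, where $V'$ keeps the Fourier coefficients with $|j|\leq\ell$. The norm of $V'$ on $\ell^2$ is bounded. By Peetre's inequality, the norm of $V''$ on each $\cH^r$ is $O(M^{-\infty})$. Set
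\[
g=(K-V''-\lambda)u,\qquad\mathcal E=\|\one_{\mathcal A_M^*}f\|+M^{-p-b}\|u\|_{-p}.
\]
Then
\[
\|\one_{\mathcal A_M^*}g\|+\ell^{-q}\|\one_{\mathcal A_M^*}u\|\leq C\mathcal E,
\]
and our goal is $\|\one_{\mathcal A_M}u\|\leq CM^b\mathcal E$. Note that the sites within distance $M^{1/4}$ of $\mathcal A_M$ belong to~$\mathcal A_M^*$. Let
\[
S=\{j\in\mathcal A_M^*:\ |d_j-\lambda|\leq\ell\}.
\]

\emph{Step 1: away from $S$.} Let $F$ be a set of sites lying within distance $M^{1/5}$ of $\mathcal A_M$, and at distance larger than $q\ell$ from $S$. The equation $(d_j-\lambda)u=g-V'u$ gives
\[
\|\one_Fu\|\leq\ell^{-1}\big(\|\one_Fg\|+C\|\one_{F^+}u\|\big),
\]
where $F^+$ is the $\ell$-neighbourhood of $F$. Applying this inequality $q$ times, we find
\begin{equation}\label{eq:away}
\|\one_Fu\|\leq C\mathcal E.
\end{equation}

\emph{Step 2: clusters.} We link two sites of $S$ when their distance is at most $L=8q\ell$, and we call the connected components \emph{clusters}. On $S$, the quantity $m\Re\omega+\frac12|n+\Re k|^2$ is $O(\ell)$. Along a path in a cluster, the successive points $\xi=n+\Re k$ therefore satisfy
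\[
|\xi'-\xi|+\big||\xi'|^2-|\xi|^2\big|\leq CL.
\]
After removing the loops of this sequence of points, Lemma~\ref{lem:chain} shows that $n$ and $|n+\Re k|^2$ vary by at most $(CL)^{C_0+1}$ on a cluster. So does $m$, up to a constant factor. The clusters thus have diameter at most $M^{1/8}$.

\emph{Step 3: near $S$.} Consider the clusters at distance at most $3q\ell$ from $\mathcal A_M$. By~\eqref{eq:where} and Step~2, the $3q\ell$-neighbourhood of each of them is contained in a box $\Lambda_{M,\alpha}$, which we choose once for all. Let $Q$ be the union of the neighbourhoods assigned to a given box $\Lambda$. Then
\[
(K_\Lambda-\lambda)\one_Qu=\one_\Lambda\big(\one_Qg+[V',\one_Q]u+V''\one_Qu\big).
\]
The commutator only involves the values of $u$ at sites within distance $\ell$ of both $Q$ and its complement. Distinct clusters are more than $8q\ell$ apart, so these sites are at distance larger than $q\ell$ from $S$. By~\eqref{eq:away}, the right-hand side has norm at most $C\mathcal E$. Hence $\|\one_Qu\|\leq CM^b\mathcal E$.

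The sites of $\mathcal A_M$ that belong to none of the $2d$ sets $Q$ are at distance larger than $3q\ell$ from $S$, and~\eqref{eq:away} applies to them.
\end{proof}

\subsection{Triples that are good at all large scales}
Suppose that $(\omega,k,\lambda)$ is $b$-good at all scales $M\geq M_0$, where $M_0$ is a scale. We apply Proposition~\ref{prop:scale} with $p=r+1$ and sum over $M$. This gives, for $r\geq0$ and $u\in\ell^2$,
\begin{equation}\label{eq:apriori}
\|u\|_r\leq C\|(K-\lambda)u\|_{r+b}+C\|u\|_{-1}+\|\one_{\jj<M_0}u\|_r ,
\end{equation}
with $C$ independent of $M_0$. In particular,
\begin{equation}\label{eq:eigen}
\|\varphi\|_r\leq CM_0^r\|\varphi\|\qquad\text{for }\varphi\in\ker(K-\lambda).
\end{equation}
This kernel is therefore finite dimensional and consists of smooth functions.

\begin{lemma}\label{lem:inv}
Let $(\omega_\iota,k_\iota,\lambda_\iota)$ be a sequence of triples, $b$-good at all scales $M\geq M_0$, that converges to a real triple $(\omega,k,\lambda)$. Let $\Pi$ be the orthogonal projector on $\ker(K(\omega,k)-\lambda)$, which may be $\{0\}$, and let $\Pi_\iota\to\Pi$ in $\Psi^{-\infty}$. Set $T_\iota=K(\omega_\iota,k_\iota)-\lambda_\iota+\Pi_\iota$. Then, for $\iota$ large,
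\[
\|u\|_r\leq C_r\|T_\iota u\|_{r+b}\qquad\text{for all } r\geq0,\ u\in\ell^2 .
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:apriori} we have $\|u\|_r\leq C_r\|T_\iota u\|_{r+b}+C_r\|u\|_{-1}$, so it is enough to treat $r=0$. If the estimate fails, then along a subsequence there are $u_\iota$ with $\|u_\iota\|=1$ and $\|T_\iota u_\iota\|_b\to0$. The norms $\|u_\iota\|_{-1}$ are bounded from below. As $\ell^2\subset\cH^{-1}$ is compact, a weak limit $u$ of $(u_\iota)$ is not zero. It solves $(K(\omega,k)-\lambda+\Pi)u=0$, which is impossible because $K(\omega,k)$ is self-adjoint.
\end{proof}

\begin{corollary}\label{cor:fredholm}
If a real triple is $b$-good at all large scales, then $K-\lambda$ maps $\cC^\infty(\T\times Y)$ onto the space of smooth functions orthogonal to $\ker(K-\lambda)$.
\end{corollary}

\begin{proof}
The matrices $K_\Lambda$ are Hermitian, so $(\omega,k,\lambda+i\eta)$ is good at the same scales for small $\eta>0$. Let $f$ be smooth. By Lemma~\ref{lem:inv}, $(K+\Pi-\lambda-i\eta)^{-1}f$ stays bounded in every $\cH^r$ along a sequence $\eta\to0$. A limit point $u$ is smooth and solves $(K-\lambda+\Pi)u=f$. If $\Pi f=0$, then $\Pi u=0$.
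\end{proof}

\section{Elimination of the resonances and proof of Theorem~\ref{theo:bands}}\label{sec:res}

In this section $(\omega,k)$ is real. A \emph{slice} of $\cP$ is either a set $\{\omega\}\times\{|k|\leq k_+\}$, with the measure $dk$, or the graph of a Lipschitz map $\omega\mapsto k(\omega)$, with the measure $d\omega$. We fix a slice, and the constants may depend on it. Let $a\geq4d+8$ be an integer, and set
\[
\mathcal R_M(\omega,k)=\{\lambda\in J:\ (\omega,k,\lambda)\text{ is not $a$-good at scale }M\}.
\]

\begin{proposition}\label{prop:res}
There are a scale $M_*$ and, for $M\geq M_*$, subsets $\mathcal X_M$ of the slice, of measure at most $CM^{-a/4}$, such that
\[
\big\|\one_{\mathcal R_M}(K)\,\one_{\jj\leq\sqrt M}\big\|\leq CM^{-a/4}\qquad\text{for }(\omega,k)\notin\mathcal X_M .
\]
\end{proposition}

\begin{proof}
Let $\mathcal X_M$ be the set where an eigenvalue $E$ of some $K_{\Lambda_{M,\alpha}}$ and an eigenvalue $E'$ of $K_{\Lambda_M^0}$ satisfy $|E-E'|<M^{-a/2}$. We label the eigenvalues of each matrix in increasing order, and we bound their variations by the min-max principle.

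When $k$ moves in the direction $\alpha$, $E$ increases at a rate at least $\sqrt{c_0M}-C$, and $E'$ varies at a rate at most $\frac14\sqrt{c_0M}+C$. When $\omega$ increases along a Lipschitz graph, $E$ decreases at a rate at least $c_0M-C\sqrt M$, and $E'$ varies at a rate at most $c_0M/16+C\sqrt M$. In both cases $E-E'$ is monotone, with a rate at least $1$ for large $M$. There are $O(M^{d+2})$ pairs $(E,E')$, so the measure of $\mathcal X_M$ is $O(M^{d+2-a/2})=O(M^{-a/4})$.

Now let $(\omega,k)\notin\mathcal X_M$ and $\eta=M^{-a}$. The set $\mathcal R_M$ is covered by $O(M^{1+d/2})$ intervals $(E-\eta,E+\eta)$ that meet $J$, with $E$ as above. Fix one of them, and let $f$ be a unit vector supported in $\{\jj\leq\sqrt M\}$. Put $\lambda=E+i\eta$ and $u=(K-\lambda)^{-1}f$, so that $\|u\|\leq M^a$.

At every scale $M'\geq4\sqrt M$, the triple $(\omega,k,\lambda)$ is $2a$-good because $\Im\lambda=\eta$, and $f$ vanishes on $\mathcal A^*_{M'}$. By Proposition~\ref{prop:scale}, the part of $u$ outside $\Lambda_M^0$ has norm $O(M^{-\infty})$. Hence
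\[
(K_{\Lambda_M^0}-\lambda)\one_{\Lambda_M^0}u=f+O(M^{-\infty}).
\]
Since $\dist(E,\Sp K_{\Lambda_M^0})\geq M^{-a/2}$, we get $\|u\|\leq CM^{a/2}$. By the spectral theorem,
\[
\|\one_{(E-\eta,E+\eta)}(K)f\|\leq2\eta\|u\|\leq CM^{-a/2}.
\]
Summing the squares, we obtain $\|\one_{\mathcal R_M}(K)f\|^2\leq CM^{1+d/2-a}\leq CM^{-a/2}$.
\end{proof}

\begin{corollary}\label{cor:regular}
Almost every point $(\omega,k)$ of the slice is regular. For these points, the triple $(\omega,k,\lambda)$ is $a$-good at all large scales for every eigenvalue $\lambda\in J$.
\end{corollary}

\begin{proof}
By the Borel-Cantelli lemma, almost every point belongs to finitely many $\mathcal X_M$. Fix such a point, and let $\mu_j$ be the spectral measure of the basis vector $\delta_j$. Proposition~\ref{prop:res} gives $\sum_M\mu_j(\mathcal R_M)<\infty$. Thus $\mu_j$-almost every $\lambda\in J$ is $a$-good at all large scales. This includes all the eigenvalues in $J$, since each of them is an atom of some $\mu_j$.

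If such a $\lambda$ is not an eigenvalue, Corollary~\ref{cor:fredholm} shows that $\delta_j\in\Ran(K-\lambda)$. Then
\[
\mu_j([\lambda-\rho,\lambda+\rho])=O(\rho^2)\qquad\text{as }\rho\to0 .
\]
By a covering argument, the points with this property form a $\mu_j$-null set. So the spectrum is pure point in $J$, and everywhere by $\omega$-periodicity. The other properties follow from~\eqref{eq:eigen} and Corollary~\ref{cor:fredholm}.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{theo:bands}]
It remains to bound the Sobolev norms. Fix $r\geq0$ and take $a>8(r+d+2)$. Let $(\omega,k)$ be as in Corollary~\ref{cor:regular}. Choose orthonormal eigenfunctions $\varphi_l$, with eigenvalues $\lambda_l\in[0,\omega)$ repeated according to multiplicity, such that the $\varphi_l(0,\cdot)$ form a basis of $L^2(Y)$. For $\psi_0\in\cC^\infty(Y)$, equation~\eqref{eq:floquet} gives
\[
U_{\omega,k}(t)\psi_0=\sum_lc_l\,{\rm e}^{-i\lambda_lt}\varphi_l(\omega t,\cdot),\qquad c_l=(\psi_0,\varphi_l(0,\cdot))_{L^2(Y)}.
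\]

Let $M_l\geq M_*$ be the smallest scale from which on $\lambda_l$ is $a$-good. By~\eqref{eq:eigen},
\[
\sup_s\|\varphi_l(s,\cdot)\|_{H^{2r}}\leq C\|\varphi_l\|_{r+1}\leq CM_l^{r+1}.
\]
The same estimate shows that half of the mass of $\varphi_l$ lies in $\{\jj\leq CM_l\}$. Hence there are $O(M^{1+d/2})$ indices with $M_l=M$, and
\begin{equation}\label{eq:sumM}
\sup_t\|U_{\omega,k}(t)\psi_0\|_{H^{2r}}\leq C\sum_{M\geq M_*}M^{r+d+2}\Big(\sum_{M_l=M}|c_l|^2\Big)^{1/2}.
\end{equation}

Let $\chi\in\cC_0^\infty((-1,1))$ be non-negative and not identically zero, and set $\Phi(s,\cdot)=\chi(s)U_{\omega,k}(s/\omega)\psi_0$. We have $\|\Phi\|_a\leq C\|\psi_0\|_{H^{2a}}$ and
\[
(\Phi,\varphi_l)=\frac{c_l}{2\pi}\int\chi(s){\rm e}^{-i\lambda_ls/\omega}ds .
\]
As $0\leq\lambda_l/\omega<1$, this gives $|c_l|\leq C|(\Phi,\varphi_l)|$. If $M_l=2M>M_*$, then $\lambda_l\in\mathcal R_M$. We split $\Phi$ at $\jj=\sqrt M$ and apply Proposition~\ref{prop:res}:
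\[
\Big(\sum_{M_l=2M}|c_l|^2\Big)^{1/2}\leq C\|\one_{\mathcal R_M}(K)\Phi\|\leq C\big(M^{-a/4}+\one_{\mathcal X_M}(\omega,k)\big)\|\psi_0\|_{H^{2a}}.
\]
The factor in parentheses has norm $O(M^{-a/8})$ in $L^2$ of the slice. By~\eqref{eq:sumM} and the choice of $a$, there is a square integrable function $G$ on the slice such that, almost everywhere,
\[
\sup_t\|U_{\omega,k}(t)\psi_0\|_{H^{2r}}\leq G(\omega,k)\|\psi_0\|_{H^{2a}}.
\]
This proves Part~(2). For Part~(1), we square this bound and integrate it over $k\in\cB$, using that the fibres of a Schwartz function are uniformly bounded in $H^{2a}(Y)$.
\end{proof}

\section{The bands and their holomorphic continuation}\label{sec:bands}

\subsection{Lipschitz bands}
From now on $a=4d+8$.

\begin{definition}
A \emph{band} consists of a compact set $Z\subset\cP$ and of a Lipschitz function $\lambda:Z\to J$ with the following properties.
\begin{enumerate}
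\item There is $M_0$ such that the triples $(\omega,k,\lambda(\omega,k))$ are $a$-good at all scales $M\geq M_0$.
\item The orthogonal projector $\Pi(\omega,k)$ on $\ker(K(\omega,k)-\lambda(\omega,k))$ has constant rank $\nu\geq1$, and is continuous from $Z$ to $\Psi^{-\infty}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:bands}
The triples of $\cP\times J$ that are $a$-good at all large scales, and for which $\lambda$ is an eigenvalue of $K(\omega,k)$, are covered by the graphs of countably many bands.
\end{lemma}

\begin{proof}
Consider those triples that are $a$-good from a given scale $M_0$ on. Take a convergent sequence of them. By~\eqref{eq:eigen}, orthonormal bases of the eigenspaces have subsequences that converge in every $\cH^r$, to an orthonormal family in the limit eigenspace. Thus this set of triples is compact, the multiplicity is upper semicontinuous on it, and $\Pi$ is continuous on each level set of the multiplicity.

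Each level set is locally compact. It is therefore a countable union of compact sets on which any two projectors satisfy $\|\Pi-\Pi'\|\leq1/2$. For two points of such a set we have, with obvious notation,
\begin{equation}\label{eq:FH}
(\lambda'-\lambda)\Pi\Pi'=\Pi(K'-K)\Pi'.
\end{equation}
Since $\|\Pi\Pi'\|\geq1/2$, it follows that $|\lambda'-\lambda|\leq C(|\omega'-\omega|+|k'-k|)$.
\end{proof}

Given a band, we extend $\lambda$ to a Lipschitz function and we put $Z_\omega=\{k:(\omega,k)\in Z\}$.

\begin{lemma}\label{lem:velocity}
For every $\omega$ and almost every $k\in Z_\omega$, one has $\Pi X(\xi)\Pi=(\xi\cdot\nabla_k\lambda)\Pi$ for all $\xi\in\R^d$.
\end{lemma}

\begin{proof}
Let $k$ be a density point of $Z_\omega$ at which $\lambda(\omega,\cdot)$ is differentiable. There are points $k'=k+h\xi+o(h)$ in $Z_\omega$ with $h\to0$. Divide~\eqref{eq:FH} by $h$ and pass to the limit.
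\end{proof}

\subsection{Continuation in a cone}
We let one parameter $\zeta$ vary in the half-plane $\C_+=\{\Im\zeta>0\}$, keeping the others real and fixed, and we write $K_\zeta$ for the operator. We allow two choices:
\begin{itemize}
\item[(A)] $\zeta=\omega$, in any dimension;
\item[(B)] $\zeta=k$, when $d=1$.
\end{itemize}
If $\Im\omega>0$, then $1+|d_j|$ is comparable to $\jj$, locally uniformly in $\omega$ and in $k\in\C^d$. In case~(B), $\Im d_j=(n+\Re\zeta)\Im\zeta$. Hence $1+|d_j|\geq c\jj^{1/2}$ locally uniformly in $\C_+$, while $|\partial_\zeta d_j|\leq C\jj^{1/2}$.

In both cases, $K_\zeta$ is a holomorphic family of closed operators on $\C_+$, whose domain is constant and compactly embedded in $\ell^2$. The operators $K_\zeta-z$, $z\in\C$, are Fredholm of index zero.

\begin{lemma}\label{lem:cone}
Consider a band. For every large enough $\kappa$ there is $h>0$ with the following property. Take a point of $Z$, and let $\zeta_0$, $\lambda_0$, $\Pi_0$ be the values of $\zeta$, $\lambda$, $\Pi$ at this point. Suppose that
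\[
0<\sigma:=\Im\zeta\leq h,\qquad|\zeta-\zeta_0|\leq2\sigma .
\]
Then $K_\zeta$ has no spectrum in the annulus $\kappa\sigma/4\leq|z-\lambda_0|\leq\kappa\sigma$. The Riesz projector $\Pi_\zeta$ for the enclosed disc satisfies $\Pi_\zeta=\Pi_0+O(\sigma)$ in $\Psi^{-\infty}$, uniformly with respect to the point of $Z$.
\end{lemma}

\begin{proof}
Let $|z-\lambda_0|\leq\kappa\sigma$, and put $\delta K=K_\zeta-K_{\zeta_0}-(z-\lambda_0)$. This diagonal operator has norm $O(\sigma)$ from $\cH^{r+1}$ to $\cH^r$.

\emph{Step 1: the boxes.} We claim that the triple given by $(\zeta,z)$ is $(a+2)$-good at all scales $M\geq M_1(\kappa)$. On a box $\Lambda=\Lambda_{M,\alpha}$, the norm of $\delta K$ is at most $CM\sigma$. If $CM\sigma\leq M^{-a}/2$, a Neumann series proves the claim.

Otherwise $\sigma\geq cM^{-a-1}$. The imaginary part of the matrix $(K_\zeta)_\Lambda-z$ is diagonal. Its entries are $\sigma m-\Im z$ in case~(A), and $\sigma(n+\Re\zeta)-\Im z$ in case~(B). By the definition of the boxes, for large $M$ they all have the same sign and modulus at least~$\sigma$. The inverse therefore has norm at most $1/\sigma\leq M^{a+2}$.

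\emph{Step 2: reduction to finite dimension.} Set $T=K_\zeta-z+\Pi_0$ and $b=a+2$. By Lemma~\ref{lem:inv} and the compactness of $Z$, there is $h>0$ such that $\|u\|_r\leq C_r\|Tu\|_{r+b}$ for $\sigma\leq h$, uniformly. The same holds for $T^*$, which corresponds to the conjugate parameters. As $T$ has index zero, it has an inverse $R$, and both $R$ and $R^*$ are uniformly bounded from $\cH^{r+b}$ to $\cH^r$ for $r\geq0$.

From $T\Pi_0=\Pi_0+\delta K\,\Pi_0$ we get $R\Pi_0=\Pi_0-R\,\delta K\,\Pi_0$, and similarly for $R^*$. Hence, in $\Psi^{-\infty}$,
\[
R\Pi_0=\Pi_0+O(\sigma),\qquad\Pi_0R=\Pi_0+O(\sigma).
\]
On $\Ran\Pi_0$, we then have
\[
F(z):=\Pi_0-\Pi_0R\Pi_0=\Pi_0R\,\delta K\,\Pi_0=\Pi_0(K_\zeta-K_{\zeta_0})\Pi_0-(z-\lambda_0)+O(\sigma^2).
\]
The first term on the right has norm at most $C_1\sigma$, where $C_1$ does not depend on $\kappa$. Take $\kappa\geq8C_1$ and decrease $h$. Then $F(z)$ is invertible in the annulus, with $F(z)^{-1}=O(1/\sigma)$. So is $K_\zeta-z=T-\Pi_0$, and
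\[
(K_\zeta-z)^{-1}=R+R\Pi_0F(z)^{-1}\Pi_0R .
\]
We integrate over a circle of the annulus, whose length is $O(\sigma)$. The term $R$ is holomorphic in the disc and does not contribute. The second term equals $\big(\Pi_0(K_\zeta-K_{\zeta_0})\Pi_0-(z-\lambda_0)\big)^{-1}\Pi_0+O(1)$, which gives $\Pi_\zeta=\Pi_0+O(\sigma)$.
\end{proof}

\subsection{Continuation in a sawtooth domain}
We use the following classical theorem of Riesz and Privalov~\cite[Chapter~6]{Po92}.

\smallskip
\emph{A bounded holomorphic function on a Jordan domain with rectifiable boundary vanishes identically if it tends to zero at each point of a boundary set of positive length.}
\smallskip

Fix a band and a vector $e\in\R^d\setminus\{0\}$. We define
\[
v(\omega,k)=\nu^{-1}\Tr\big(X(e)\Pi(\omega,k)\big),\qquad Z'=\{(\omega,k)\in Z:\ \Pi X(e)\Pi=v\Pi\}.
\]
The function $v$ is continuous and $Z'$ is compact. By Lemma~\ref{lem:velocity}, $Z'_\omega$ has full measure in $Z_\omega$, and $v=e\cdot\nabla_k\lambda$ almost everywhere on it.

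We apply Lemma~\ref{lem:cone} with $\kappa$ larger than $16$ times the Lipschitz constant of the band. For a compact set $S\subset\R$ of positive measure and of diameter less than $h$, we set
\[
\Omega_S=\{\zeta\in\C:\ \min S<\Re\zeta<\max S,\ \ \dist(\Re\zeta,S)<\Im\zeta<h\}.
\]
This is a Jordan domain whose boundary is rectifiable and contains $S$.

\begin{proposition}\label{prop:saw}
Fix the parameters other than $\zeta$, and suppose that the points given by $\zeta\in S$ belong to $Z'$. Then there are bounded holomorphic functions $\lambda_\zeta$ and $v_\zeta$ on $\Omega_S$ with the following properties. The number $\lambda_\zeta$ is an isolated eigenvalue of $K_\zeta$, whose Riesz projector $\Pi_\zeta$ has rank $\nu$ and satisfies
\begin{equation}\label{eq:saw}
K_\zeta\Pi_\zeta=\lambda_\zeta\Pi_\zeta,\qquad\Pi_\zeta X(e)\Pi_\zeta=v_\zeta\Pi_\zeta .
\end{equation}
Moreover, $v_\zeta$ tends to $v$ at each point of $S$.
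\end{proposition}

\begin{proof}
Let $\zeta\in\Omega_S$ and $\sigma=\Im\zeta$. A nearest point $\zeta_0\in S$ satisfies $|\zeta-\zeta_0|\leq\sqrt2\,\sigma$, so Lemma~\ref{lem:cone} applies at $\zeta$ and in a neighbourhood of $\zeta$. Let $\zeta_0'\in S$ be another point with $|\zeta-\zeta_0'|\leq2\sigma$. The values of $\lambda$ at $\zeta_0$ and $\zeta_0'$ differ by at most $\kappa\sigma/4$. Hence the two discs contain the same part of the spectrum, and they define the same projector.

Thus $\Pi_\zeta$ is well defined, holomorphic and bounded in $\Psi^{-\infty}$ on $\Omega_S$, and it has rank $\nu$. As $\Pi$ is continuous on $Z$, $\Pi_\zeta$ tends to $\Pi$ at each point of $S$. Put
\[
\lambda_\zeta=\nu^{-1}\Tr(K_\zeta\Pi_\zeta),\qquad v_\zeta=\nu^{-1}\Tr(X(e)\Pi_\zeta).
\]
The matrix elements of $(K_\zeta-\lambda_\zeta)\Pi_\zeta$ and of $\Pi_\zeta(X(e)-v_\zeta)\Pi_\zeta$ are bounded holomorphic functions that tend to zero on $S$. By the Riesz-Privalov theorem they vanish identically.
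\end{proof}

\section{Absence of affine bands at complex frequencies}\label{sec:complex}

Fix $k_0\in\R^d$ and $e\in\Gamma\setminus\{0\}$. For $\omega\in\C_+$ and $z\in\C$, put $\mathcal K(\omega,z)=K(\omega,k_0+ze)$. This is a holomorphic family with domain $\cH^1$. For $\tau\geq0$ we have
\[
\big|\omega m+\tfrac12|n|^2+\tau\big|\geq c(\omega)\big(|m|+|n|^2+\tau\big),
\]
so $\mathcal K(\omega,z)+\tau$ is invertible for large $\tau$. The spectrum is therefore discrete, and it is invariant under $\lambda\mapsto\lambda+\omega$. By analytic Fredholm theory, the set of $(\omega,z,\lambda)$ with $\lambda\in\Sp\mathcal K(\omega,z)$ is locally the zero set of a holomorphic function.

If $z$ is real, pairing the eigenvalue equation with the eigenfunction gives $\lambda=\omega p+p'$, with $p\in\R$ and $p'\geq-\|V\|_\infty$. Hence
\begin{equation}\label{eq:upper}
\Im\frac\lambda\omega\leq\|V\|_\infty\frac{\Im\omega}{|\omega|^2}\qquad\text{for }\lambda\in\Sp\mathcal K(\omega,z),\ z\in\R.
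\end{equation}

\begin{proposition}\label{prop:affine}
There are at most countably many $\omega\in\C_+$ for which one can find $\lambda,v\in\C$ such that $\lambda+vz\in\Sp\mathcal K(\omega,z)$ for all $z\in\C$.
\end{proposition}

\begin{proof}
\emph{Step 1: the slopes.} The triples $(\omega,\lambda,v)$ with this property form an analytic subset of $\C_+\times\C^2$, being an intersection of analytic sets. This subset is a countable union of connected complex manifolds (see~\cite{Ch89} for analytic sets). Letting $z\to\pm\infty$ in~\eqref{eq:upper}, we see that the holomorphic function $v/\omega$ is real on it. So $v/\omega$ takes countably many values. It is then enough to show that, for each $c\in\R$, the analytic set
\[
\mathcal F=\{(\omega,\lambda)\in\C_+\times\C:\ \lambda+c\,\omega z\in\Sp\mathcal K(\omega,z)\text{ for all }z\in\C\}
\]
is countable.

\emph{Step 2: large $\Im\omega$.} Let $\sigma=\Im\omega>2\|V\|_\infty$ and $\lambda\in\C$. For $z=x+iy$,
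\[
\Im(d_j-\lambda-c\,\omega z)=\sigma m+y\,n\cdot e+x\,(y|e|^2-c\sigma)+\beta,
\]
where $\beta=y\,k_0\cdot e-\Im\lambda-cy\Re\omega$ depends neither on $j$ nor on $x$. Choose $y\in\{\sigma/2\pi,\sigma/\pi\}$ with $y|e|^2\neq c\sigma$. As $n\cdot e\in2\pi\Z$, the number $\sigma m+y\,n\cdot e$ belongs to $\sigma\Z$. Choose $x$ so that the last two terms add up to $\sigma/2$. Then $|d_j-\lambda-c\,\omega z|\geq\sigma/2>\|V\|_\infty$ for all $j$, and $\mathcal K(\omega,z)-\lambda-c\,\omega z$ is invertible. Thus $\mathcal F$ has no point with $\Im\omega>2\|V\|_\infty$.

\emph{Step 3: subharmonicity.} The fibre of $\mathcal F$ above $\omega$ is contained in $\Sp\mathcal K(\omega,0)$, hence is discrete. So $\mathcal F$ is the union of a countable set and of a closed analytic curve $\mathcal G$, possibly empty, which is invariant under $(\omega,\lambda)\mapsto(\omega,\lambda+\omega)$. Define
\[
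w(\omega)=\sup\{\Im(\lambda/\omega):\ (\omega,\lambda)\in\mathcal G\}\in[-\infty,\infty),\qquad\omega\in\C_+ .
\]
By~\eqref{eq:upper}, $w$ is locally bounded from above. In the supremum we may impose $0\leq\Re(\lambda/\omega)\leq1$. By compactness, $w$ is upper semicontinuous, and the supremum is attained when it is finite.

Suppose that it is attained at $(\omega_0,\lambda_0)$. Near this point, $\mathcal G$ is the zero set of a Weierstrass polynomial in $\lambda$. Its roots $\lambda_1(\omega),\dots,\lambda_q(\omega)$, $q\geq1$, are all equal to $\lambda_0$ at $\omega_0$, and their sum is holomorphic. The harmonic function $q^{-1}\sum_i\Im(\lambda_i(\omega)/\omega)$ is at most $w$ near $\omega_0$, and it equals $w$ at~$\omega_0$. So $w$ satisfies the sub-mean inequality on small circles.

Therefore $w$ is either subharmonic on $\C_+$ or identically $-\infty$. By Step~2 it equals $-\infty$ on an open set, which excludes the first case. Hence $\mathcal G$ is empty.
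\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{The velocity of a band has no atoms}

\begin{proposition}\label{prop:atoms}
Consider a band and $e\in\Gamma\setminus\{0\}$. For almost every $\omega$, and for every $\omega$ if $d=1$, all the level sets of $k\mapsto e\cdot\nabla_k\lambda(\omega,k)$ in $Z_\omega$ have measure zero.
\end{proposition}

\begin{proof}
It is equivalent to prove this for the function $v$ on $Z'_\omega$.

\emph{Any dimension.} By Fubini's theorem, it suffices to show that the compact set
\[
\mathcal Y=\{(\omega,k,k'):\ k,k'\in Z'_\omega,\ \ v(\omega,k)=v(\omega,k')\}
\]
has measure zero. Suppose that it does not. Then there are $k_0$, $k'$ and uncountably many $z\in\R$ such that $\{\omega:(\omega,k_0+ze,k')\in\mathcal Y\}$ has positive measure. For each of these $z$, choose in this set a compact subset $S_z$ of positive measure and of diameter less than $h$.

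We apply Proposition~\ref{prop:saw} in case~(A) twice, at the quasi-momenta $k_0+ze$ and $k'$. The two functions $v_\zeta$ have the same limits on $S_z$. By the Riesz-Privalov theorem, they coincide on $\Omega_{S_z}$.

Since $\C_+$ has a countable basis of discs, one disc is contained in $\Omega_{S_z}$ for uncountably many~$z$. Fix a frequency $\omega$ in this disc, outside the countable set of Proposition~\ref{prop:affine} for the line $k_0+\C e$. The operator $K(\omega,k')$ has countably many eigenvalues, and each of them determines at most one number $v_\zeta$ through~\eqref{eq:saw}. Hence there is $v\in\C$ such that, for uncountably many $z$, the operator $\mathcal K(\omega,z)$ has a semisimple eigenvalue $\lambda_z$ whose Riesz projector $\Pi_z$ satisfies
\[
\Pi_z\,\partial_z\mathcal K(\omega,z)\,\Pi_z=v\Pi_z .
\]
By first order perturbation theory for semisimple eigenvalues~\cite[II.2.3 and VII.1.3]{Kato}, the eigenvalues of $\mathcal K(\omega,z')$ near $\lambda_z$ are of the form $\lambda_z+v(z'-z)+o(z'-z)$.

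The analytic curve $\{(z,\lambda):\lambda\in\Sp\mathcal K(\omega,z)\}$ contains no line $z={\rm constant}$. Apart from countably many points, it is thus covered by countably many open pieces, each of which is the graph of a holomorphic function on a disc. One of these functions has derivative $v$ at uncountably many points, so it is affine. The curve then contains a piece of a line $z\mapsto\lambda+vz$, and hence the whole line. This contradicts the choice of $\omega$.

\emph{Dimension one.} We may take $e=1$ in the definition of $v$. Fix $\omega$, and suppose that $v=c$ on a compact set $S\subset Z'_\omega$ of positive measure and of diameter less than $h$. We apply Proposition~\ref{prop:saw} in case~(B). The Riesz-Privalov theorem gives $v_\zeta=c$ on $\Omega_S$. Since $\partial_\zeta\lambda_\zeta=\nu^{-1}\Tr(\partial_\zeta K_\zeta\,\Pi_\zeta)=v_\zeta$, we get $\lambda_\zeta=\lambda_*+c\zeta$ for a constant $\lambda_*$.

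The Fredholm operators $K_\zeta-\lambda_*-c\zeta$ are then non-invertible on an open set, hence on all of~$\C_+$. On the other hand,
\[
\Im(d_j-\lambda_*-c\zeta)=(n+\Re\zeta-c)\Im\zeta-\Im\lambda_* .
\]
If $\Re\zeta-c\notin\Gamma^*$ and $\Im\zeta$ is large, the modulus of this number exceeds $\|V\|_\infty+1$ for all $j$. The operator is then invertible, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:thomas} and Corollary~\ref{cor:decay}}
Let $\mathcal N$ be the union of the exceptional sets of Proposition~\ref{prop:atoms}, over the bands of Lemma~\ref{lem:bands}, over $e\in\Gamma\setminus\{0\}$, and over a sequence of intervals $[\omega_-,\omega_+]$ covering $(0,\infty)$. Fix $\omega\notin\mathcal N$. We drop it from the notation of the bands.

We call \emph{wave packet} a function $\psi_0\in L^2(\R^d)$ whose fibres are $\varphi_k(0,\cdot)$, where
\[
\varphi_k=f(k)\Pi(k)\phi .
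\]
Here $\Pi$ is the projector of one of the bands, $\phi\in\ell^2$, and $f$ is bounded and measurable. We require that $f$ vanishes outside $\{k\in Z_\omega:\lambda(k)<\omega\}$ and near the boundary of $\cB$. By Corollary~\ref{cor:regular} and Lemma~\ref{lem:bands}, the wave packets span a dense subspace of $L^2(\R^d)$. By~\eqref{eq:floquet}, the fibres of $U_\omega(t)\psi_0$ are ${\rm e}^{-i\lambda(k)t}\varphi_k(\omega t,\cdot)$.

\smallskip
\emph{Absolute continuity.} Up to a constant factor, the spectral measure of a wave packet for the monodromy operator is the image of $\|\varphi_k\|^2dk$ under $k\mapsto{\rm e}^{-2\pi i\lambda(k)/\omega}$. The gradient of a Lipschitz function vanishes almost everywhere on the preimage of a null set. By Proposition~\ref{prop:atoms}, $\nabla\lambda\neq0$ almost everywhere on $Z_\omega$. This spectral measure is therefore absolutely continuous, and Part~(1) follows by density.

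\smallskip
\emph{Asymptotic velocity.} On almost every fibre, define ${\bf v}$ as the multiplication by $\nabla\lambda(k)$ on the functions $\varphi(0,\cdot)$ with $\varphi\in\Ran\Pi(k)$ and $\lambda(k)<\omega$. By Lemma~\ref{lem:velocity}, this does not depend on the band that contains the eigenvalue. We obtain $d$ commuting self-adjoint operators on $L^2(\R^d)$. By Proposition~\ref{prop:atoms} and density, $e\cdot{\bf v}$ has no eigenvalue for $e\in\Gamma\setminus\{0\}$.

Let $\xi\in\R^d$ and let $\psi_0$ be a wave packet. For large $t$, the fibres of ${\rm e}^{i\xi\cdot x/t}U_\omega(t)\psi_0$ are
\[
{\rm e}^{-it\lambda(k-\xi/t)}\varphi_{k-\xi/t}(\omega t,\cdot).
\]
Translations are continuous in $L^2(\R^d_k,\cH^1)$, and $\cH^1\subset\cC(\T,L^2(Y))$. Moreover, $t(\lambda(k)-\lambda(k-\xi/t))$ tends to $\xi\cdot\nabla\lambda(k)$ almost everywhere. By dominated convergence, these fibres are equal to
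\[
{\rm e}^{i\xi\cdot\nabla\lambda(k)}{\rm e}^{-it\lambda(k)}\varphi_k(\omega t,\cdot)+o(1)\qquad\text{in }L^2(\cB\times Y).
\]
By density, $U_\omega(t)^*{\rm e}^{i\xi\cdot x/t}U_\omega(t)$ converges strongly to ${\rm e}^{i\xi\cdot{\bf v}}$. L\'evy's continuity theorem now gives Part~(2), where $\varsigma$ is the joint spectral measure of ${\bf v}$ in the state $\psi_0$.

\smallskip
\emph{The corollary.} If finite measures converge narrowly to a measure without atoms, the largest mass that they give to a ball of radius $\rho(t)/t\to0$ tends to zero. This is the first assertion. For the second one, we interpolate on unit balls:
\[
\|\psi(t)\|_{L^\infty}^2\leq C\|\psi(t)\|_{H^{2d}}\,\sup_{x_0}\|\psi(t)\|_{L^2(|x-x_0|\leq1)} .
\]
The first factor is bounded by Theorem~\ref{theo:bands}. \qed

\subsection{Proof of Theorem~\ref{theo:mass}}
Once regularity is known, we can use a two-scale expansion as in the static case~\cite{AP05}. We first fix $l$ and omit this index. The function
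\[
{\rm e}^{i(k\cdot x/\eps-\lambda t/\eps^2)}W(t,x;\omega t/\eps^2,x/\eps)
\]
solves the equation in~\eqref{eq:eps} as soon as
\begin{equation}\label{eq:W}
i\partial_tW=\eps^{-2}\big(K(\omega,k+\eps D_x)-\lambda\big)W+V_{\rm ext}W .
\end{equation}
We have $K(\omega,k+\eps\xi)=K(\omega,k)+\eps X(\xi)+\frac12\eps^2|\xi|^2$. Define
\[
T_1=-RX\Pi,\qquad T_2=R(T_1A-XT_1),\qquad T^\eps=\Pi+\eps T_1+\eps^2T_2 .
\]
By regularity, these are polynomials in $\xi$ whose coefficients map $E$ into $\cC^\infty(\T\times Y)$. Comparing the terms of order $1$, $\eps$ and $\eps^2$, we find
\[
\big(K(\omega,k+\eps\xi)-\lambda\big)T^\eps(\xi)=T^\eps(\xi)\big(\eps A(\xi)+\eps^2B(\xi)\big)+O\big(\eps^3(1+|\xi|)^4\big).
\]

The operators $A(D_x)$ and $B(D_x)$ are symmetric and commute with $x$-derivatives. So the solution $a^\eps$ of~\eqref{eq:env} is bounded in every Sobolev space, uniformly for $\eps>0$ and $|t|\leq T$. The commutator of $T^\eps(D_x)$ with $V_{\rm ext}$ is of order $\eps$. Therefore $W=T^\eps(D_x)a^\eps$ solves~\eqref{eq:W} up to a remainder.

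This remainder, as well as $W-a^\eps$, is a finite sum of products of a fixed smooth function of $(s,y)$ and of a function that is $O(\eps)$ in $L^2(\R^d_x)$. Both remain $O(\eps)$ after the substitution $(s,y)=(\omega t/\eps^2,x/\eps)$. By Duhamel's formula, the solution of~\eqref{eq:eps} with $W_0=a_{l,0}(x;0,y)$ equals the $l$-th term of the statement up to $O(\eps)$.

For the general datum, let $W_L=W_0-\sum_{l\leq L}a_{l,0}(x;0,y)$. As $\eps\to0$, the norm $\|W_L(x,x/\eps)\|_{L^2}$ tends to $\|W_L\|_{L^2(\R^d\times Y)}$, and the latter tends to zero as $L\to\infty$. The flow of~\eqref{eq:eps} is unitary, so the first assertion follows.

\smallskip
Now let $\lambda_l$ be simple. Then $A_l(\xi)=v_l\cdot\xi$ and $a_l^\eps=\alpha_l^\eps(t,x)\varphi_l$, with $\varphi_l$ normalized. The function $\beta(t,x)=\alpha_l^\eps(t,x+v_lt/\eps)$ solves
\[
i\partial_t\beta=B_l(D_x)\beta+V_{\rm ext}(t,x+v_lt/\eps)\beta .
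\]
It is bounded in $H^1$, and hence $x\beta$ is bounded in $L^2$, uniformly for $\eps>0$ and $|t|\leq T$. If $v_l\neq0$ and $t\neq0$, it follows that $\alpha_l^\eps(t)\to0$ in $L^2_{\rm loc}$.

If $v_l=0$, then $\alpha_l^\eps$ does not depend on $\eps$. Finally, by the Riemann-Lebesgue lemma, the functions $(\varphi_l\overline{\varphi_{l'}})(s,x/\eps)$ converge weakly to their mean value in $y$, uniformly in $s$. This mean value is $\delta_{ll'}$. The second assertion follows by expanding $|\psi^\eps|^2$ and letting $\eps\to0$, then $L\to\infty$. \qed

\appendix
\section{Chains of lattice points}\label{app:chains}

The following lemma goes back to Bourgain~\cite{Bo98,Bo99}; see~\cite{BM19} for general lattices. We include a proof for completeness.

\begin{lemma}\label{lem:chain}
There is $C_0\geq1$, depending only on $\Gamma$, with the following property. Let $L\geq2$ and $k\in\R^d$. If $\xi_0,\dots,\xi_N$ are distinct points of $k+\Gamma^*$ such that
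\[
|\xi_{i+1}-\xi_i|+\big||\xi_{i+1}|^2-|\xi_i|^2\big|\leq L\qquad(0\leq i<N),
\]
then $N\leq L^{C_0}$.
\end{lemma}

\begin{proof}
We prove by induction on $r$ that $N\leq L^{c_r}$ when the differences $\xi_i-\xi_{i'}$ span a space $F$ of dimension at most $r$. For $r=0$ we have $N=0$.

Let $r\geq1$ and $N'=\lfloor L^{c_{r-1}}\rfloor+1$. We may assume that $N\geq N'$. Each $\xi_i$ belongs to a subchain with $N'$ steps. By the induction hypothesis, the differences of this subchain span a space of dimension $r$, which must be $F$. So $F$ has a basis $\beta_1,\dots,\beta_r\in\Gamma^*$ of the form $\beta_p=\xi_{i_p}-\xi_i$, with $|i_p-i|\leq N'$. With $\rho=LN'$,
\[
|\beta_p|\leq\rho,\qquad|\xi_i\cdot\beta_p|=\tfrac12\big||\xi_{i_p}|^2-|\xi_i|^2-|\beta_p|^2\big|\leq\rho^2 .
\]
The non-zero vector $\beta_1\wedge\dots\wedge\beta_r$ belongs to a fixed lattice, so its length is bounded from below. By Cramer's rule, the orthogonal projection of $\xi_i$ on $F$ has length at most $C\rho^{r+1}$. The differences of these projections are the non-zero vectors $\xi_i-\xi_{i'}$ of $\Gamma^*$, so the projections are uniformly separated. Hence $N\leq C\rho^{r(r+1)}\leq L^{c_r}$ for a suitable $c_r$.
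\end{proof}

\end{document}
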